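\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,geometry,enumitem,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{conj}[theorem]{Conjecture}

\newcommand{\eps}{\varepsilon}
\newcommand{\ex}{\mathbb{E}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\Gd}{G^k_{\mathrm{div}}(n,p)}
\newcommand{\sm}{\setminus}
\newcommand{\step}[1]{\smallskip\noindent\emph{#1}}

\title{The threshold for Euler tours in random hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine when a random $k$-uniform hypergraph with all vertex degrees divisible by $k$ has a tight Euler tour. For every $k\ge3$ the threshold has order $\log n/n$. For $k\ge4$ it is sharp, and we find the limiting probability in the critical window: with high probability the only obstruction is an edge which a tour could not both enter and leave.
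\end{abstract}

\maketitle

\section{Introduction}

A graph without isolated vertices has an Euler tour precisely when it is connected and all its degrees are even. So, once parity is taken care of, asking when a random graph has an Euler tour is asking when it is connected. No such criterion can be expected for hypergraphs, as the decision problem is NP-complete already in the $3$-uniform case~\cite{LNR}. We show that random hypergraphs nevertheless have Euler tours essentially as soon as local considerations allow.

\subsection{Tight Euler tours and universal cycles}
A \emph{(tight) Euler tour} of a $k$-graph $G$ is a cyclic sequence of vertices in which any $k$ consecutive terms form an edge, and every edge occurs in this way exactly once. Each appearance of a vertex accounts for $k$ edges at that vertex. Hence $G$ can only have an Euler tour if it is \emph{divisible}, meaning that $k$ divides every vertex degree.

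Euler tours of the complete $k$-graph are the universal cycles of Chung, Diaconis and Graham~\cite{CDG}, who conjectured that divisibility suffices when the number $n$ of vertices is large. Glock, Joos, K\"uhn and Osthus~\cite{GJKO} proved this, and more generally handled quasirandom $k$-graphs of constant density. Piga and Sanhueza-Matamala~\cite{PS} (for $k=3$) and Lo, Piga and Sanhueza-Matamala~\cite{LPS} showed that divisibility also suffices when the minimum codegree is at least $(2/3+o(1))n$.

All of these results concern dense hypergraphs, and all decompose most of the edges into tight cycles of bounded length; in~\cite{GJKO} this is done using the existence of $F$-designs~\cite{GKLO}. In the binomial random $k$-graph $G^k(n,p)$, the expected number of tight cycles of length $j$ is at most $(np)^j$. So when $p=n^{-1+o(1)}$, almost no edge lies in a short cycle, and a different approach is needed.

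\subsection{Tight Euler tours in random hypergraphs}
Let $\Gd$ denote $G^k(n,p)$ conditioned on being divisible. We call a set of $k-1$ vertices a \emph{facet}. A tour enters and leaves each edge through two different facets, and both of these lie in further edges. So there is no tour if some edge is a \emph{dead end}, meaning that at most one of its $k$ facets lies in another edge. Our main result is that nothing else goes wrong. As usual, `whp' means with probability tending to $1$ as $n\to\infty$.

\begin{theorem}\label{thm:sharp}
Let $k\ge4$ and $1/n\le p\le1/2$. Then whp $\Gd$ has a tight Euler tour if and only if it has no dead end. Moreover, if $np=\log n+\frac{\log\log n}{k-1}+c_n$, then
\[
\pr\big[\Gd\text{ has a tight Euler tour}\big]\to
\begin{cases}
0&\text{if }c_n\to-\infty,\\
\exp\big(-e^{-(k-1)x}/(k-1)!\big)&\text{if }c_n\to x\in\mathbb{R},\\
1&\text{if }c_n\to\infty.
\end{cases}
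\]
\end{theorem}

Our second result includes the case $k=3$. It says that a constant factor above the threshold, a random $k$-graph plays the role that a spanning tree plays for graphs: it forces an Euler tour in \emph{every} divisible $k$-graph containing it.

\begin{theorem}\label{thm:universal}
For every $k\ge3$ there exists $C>0$ such that the following holds for $p\ge C\log n/n$. Whp, every divisible $k$-graph on $[n]$ which contains $G^k(n,p)$ has a tight Euler tour. If also $p\le1/2$, then whp $\Gd$ has a tight Euler tour.
\end{theorem}

For every $k\ge3$ there are whp dead ends when $1\le np\le\log n$ (see Lemma~\ref{lem:dead}), so Theorem~\ref{thm:universal} is best possible up to the value of~$C$. Applied to the complete $k$-graph, it gives a proof of the Chung--Diaconis--Graham conjecture which uses no results on designs.

Here is an outline of the argument. To find a tour, we must order the vertices within each edge so that every ordered facet is entered as often as it is left. A rounding argument achieves this up to a small error. Most of the error can be removed by network flows, but one part cannot. This part is an integer vector $w$ indexed by \emph{pairs} of vertices. We have a random supply of gadgets, each of which can change $w$ by a sparse vector, and we need a subset of them which cancels $w$ exactly. Rather than constructing this subset, we follow the set of all subset sums as the gadgets are revealed. An isoperimetric inequality shows that this set first grows to fill half of a suitable box, and that its complement is then eroded until no short vector is left in it. For $k\ge4$ there are far more edges than pairs of vertices. This slack is what allows us to work at the exact threshold.

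\subsection{Related research and open questions}
Viewing an Euler tour as a balanced digraph on ordered facets is a standard device, which underlies the early work on universal cycles (see~\cite{hurlbert}) and the tour-trail decompositions of~\cite{PS,LPS}. The idea of following subset sums as random generators are added goes back to Erd\H{o}s and R\'enyi~\cite{ER}. Hoffman, Kahle and Paquette~\cite{HKP} and \L{}uczak and Peled~\cite{LP} used related exposure arguments for the integral homology of random complexes. There the coefficients may be arbitrary integers, whereas we can use each gadget only once. Our isoperimetric inequality combines the subadditivity of entropy with comparison by paths, as in~\cite{DS}.

Exact balancing of vectors has also been studied by Fourier and second moment methods~\cite{ANW,FS,KLP}. For clique decompositions of sparse random graphs see~\cite{DKP}, and for their fractional relaxation in random hypergraphs see~\cite{JS,tran}.

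When $k=3$, pairs and facets are the same objects, the slack mentioned above disappears, and we do not determine the constant in the threshold.

\begin{conj}
Theorem~\ref{thm:sharp} also holds for $k=3$.
\end{conj}

Our proof is not constructive, and it would be interesting to find the tours in polynomial time.

\section{Proof}

Throughout, $k\ge3$ is fixed, $V=[n]$, and $n$ is large. Constants implicit in $O(\cdot)$ may depend on all fixed parameters, and those in $O_k(\cdot)$ depend only on~$k$.

\subsection{Imbalances}
A \emph{word} is an ordered facet, and a \emph{tuple} is an ordered $k$-set. The letter $\tau$ always denotes an ordered $(k-2)$-set. We regard the tuple $(x_1,\dots,x_k)$ as an arc from the word $(x_1,\dots,x_{k-1})$ to the word $(x_2,\dots,x_k)$. An \emph{arrangement} of a $k$-graph $G$ chooses one tuple on each edge. The \emph{imbalance} $b(\bx)$ of a word $\bx$ is its indegree minus its outdegree. For a facet $S$, let $b(S)$ be the sum of $b(\bx)$ over the orderings $\bx$ of~$S$. By Euler's theorem for digraphs, $G$ has an Euler tour if it has an arrangement with $b=0$ whose arcs form a connected digraph.

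A \emph{chain} is an integer function $z$ on ordered pairs of distinct vertices with $z(uv)=-z(vu)$. We identify it with the vector $(z(uv))_{u<v}\in\bZ^d$, where $d:=\binom n2$. Let $[uv]$ be the chain with value $1$ on $uv$ and value $0$ on all pairs other than $uv$ and $vu$. We identify a directed cycle with the sum of its arcs, and write $\triangle(xyz):=[xy]+[yz]+[zx]$. Put $\partial z(v):=\sum_uz(uv)$ and
\[
\Lambda:=\{z: k\mid\partial z(v)\text{ for all }v\}\quad\text{if }k\ge4.
\]
For $k=3$ we define $\Lambda$ in the same way, but also require that $\sum_{u<v}z(uv)$ is even.

To an arrangement we associate the chain $w:=\sum_{\bx}b(\bx)\sum_{i<j}[x_ix_j]$. The contribution of the tuple $(x_1,\dots,x_k)$ to $w$ is
\begin{equation}\label{eq:w}
\sum_{1<i<k}\big([x_ix_1]+[x_ix_k]\big).
\end{equation}
Thus $w$ is unchanged if we exchange the first and last entries of a tuple. If instead we replace $(\tau,x,y)$ by $(\tau,y,x)$, which we call a \emph{switch}, then $w$ decreases by
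\begin{equation}\label{eq:phi}
\varphi_\tau(x,y):=2[xy]+\sum_{v\in\tau}\big([vy]-[vx]\big)=k[xy]-\sum_{v\in\tau}\triangle(vxy).
\end{equation}
A switch also increases $b(\tau\cup\{x\})$ by one, decreases $b(\tau\cup\{y\})$ by one, and changes no other~$b(S)$.

\begin{lemma}\label{lem:lattice}
Consider an arrangement of a divisible $k$-graph. If $k=3$, then $w\in\Lambda$, and $w=0$ implies that every $b(S)$ is even. If $k\ge4$ and every $b(S)$ is even, then $w/2\in\Lambda$.
\end{lemma}

\begin{proof}
Let $e_v$ be the number of tuples with first or last entry~$v$. By~\eqref{eq:w} we have $\partial w(v)=ke_v-2\deg(v)$. Moreover, $e_v\equiv\sum_{S\ni v}b(S)$ and $w(uv)\equiv\sum_{S\ni u,v}b(S)$ modulo~$2$. Finally, if $k=3$ then the entries of~\eqref{eq:w} have an even sum.
\end{proof}

We will use the following form of the Beck--Fiala theorem~\cite{BF}.

\begin{lemma}\label{lem:BF}
Let $A_1,\dots,A_m$ be finite sets of vectors of $\ell_1$-norm at most~$t$, and let $y_i$ lie in the convex hull of~$A_i$. Then there are $a_i\in A_i$ with $\|\sum_i(a_i-y_i)\|_\infty\le2t$.
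\end{lemma}

\begin{proof}
Write each $y_i$ as a convex combination, and suppose that $N>0$ of the coefficients lie in $(0,1)$. These belong to at most $N/2$ of the sets. Call a coordinate active if the corresponding $N$ vectors have total absolute value more than $2t$ there. Fewer than $N/2$ coordinates are active. So we can move the $N$ coefficients, preserving the sum of the coefficients in each set and all active coordinates of $\sum_iy_i$, until one of them reaches $0$ or~$1$. Repeat this. Once a coordinate is inactive, it changes by at most $2t$ in total.
\end{proof}

\subsection{Subset sums of random gadgets}
If $k=3$, put $\ell:=1$. In this case a \emph{gadget} $g$ is a tuple $(\tau,x,y)$, and its chain is $a(g):=\varphi_\tau(x,y)$.

If $k\ge4$, let $\ell$ be the least odd integer above $\log^2n$. Now a gadget $g$ consists of an ordered $(k-2)$-set $\tau$, a sequence $x_1,\dots,x_\ell$ of distinct vertices outside~$\tau$, and signs $\eps_1,\dots,\eps_\ell$. We view the sequence as a directed cycle~$Z$. The tuples of $g$ are $(\tau,x_i,x_{i+1})$ for $\eps_i=1$ and $(\tau,x_{i+1},x_i)$ for $\eps_i=-1$. Its chain is
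\begin{equation}\label{eq:gadget}
a(g):=\frac12\sum_{i=1}^\ell\eps_i\varphi_\tau(x_i,x_{i+1})=Z-\sum_{i:\,\eps_i=-1}\varphi_\tau(x_i,x_{i+1}).
\end{equation}
Switching all tuples of $g$ decreases $w$ by $2a(g)$ and preserves the parity of every~$b(S)$.

In both cases, $a(g)\in\Lambda$ and $\|a(g)\|_\infty\le2$. Let $M$ be the total number of gadgets. Given a constant $c>0$, a set $\cG$ of gadgets is \emph{$c$-dense} if the following two conditions hold.
\begin{itemize}
\item $\cG$ is closed under reordering (if $k=3$) or under changing signs (if $k\ge4$).
\item Prescribe at most two vertices of a gadget together with their positions, which must be outside $\tau$ if $k\ge4$. Then $\cG$ contains all but an $n^{-c}$-proportion of the gadgets which agree with this.
\end{itemize}
By the first condition, the set of chains of gadgets in $\cG$ is closed under negation. The following lemma is the heart of the proof.

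\begin{lemma}\label{lem:absorb}
There exists $C_0=C_0(k)$ such that the following holds for every fixed $c>0$. Let $1\le R\le n^k$ and $m:=\lceil(C_0\ell)^{C_0}R\log(2R)\,n^2\log n\rceil$. Consider a random process which produces gadgets $g_1,\dots,g_m$. Suppose that the history before step $t$ determines a set $\cG_t$ of gadgets, each of which has conditional probability at least $1/M$ of being~$g_t$, and that whp all $\cG_t$ are $c$-dense. Then whp every $z\in\Lambda$ with $\|z\|_\infty\le R$ equals $\sum_{t\in I}a(g_t)$ for some $I\subseteq\{t:g_t\in\cG_t\}$.
\end{lemma}

We first show that small chains can be simulated by gadgets without leaving a box. An \emph{elementary chain} on a $4$-set $Y$ is a chain $\zeta\in\Lambda$ which is supported on the pairs in~$Y$ and satisfies $\|\zeta\|_\infty\le2k$.

\begin{lemma}\label{lem:routes}
There is an integer $h\le(C_1\ell)^{C_1}$, where $C_1=C_1(k)$, such that for every $4$-set $Y$ there are a random set $L_Y$ of at most $h$ gadgets and a random family of at most $h$ \emph{routes} with the following properties. Each route is a sequence of at most $h$ terms $\pm a(g)$ with $g\in L_Y$, whose partial sums have $\ell_1$-norm at most~$h$.
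\begin{enumerate}[label=\upshape(R\arabic*)]
\item\label{R1} If $Y$ is uniformly random, each gadget lies in $L_Y$ with probability at most $4h/M$. If $\cG$ is $c$-dense, then for every $Y$ we have $L_Y\subseteq\cG$ with probability $1-o(1)$.
\item\label{R2} Let $Q$ be the set of pairs disjoint from $Y$ on which some $a(g)$ with $g\in L_Y$ is non-zero. Then $|Q|\le h$, and the law of $Q$ is invariant under permutations of $V\sm Y$.
\item\label{R3} Let $J\supseteq[-2h,2h]$ be an interval and let $\zeta$ be an elementary chain on~$Y$. Suppose that $z,z+\zeta\in J^d$ and that $z(f)\pm h\in J$ for all $f\in Q$. Then some route has sum $\zeta$, and adding any of its partial sums to $z$ gives a point of~$J^d$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a random $k$-set $Y'\subseteq V\sm Y$. We call a pair \emph{inner} if it lies in $Y$, a \emph{star pair} if it joins $Y$ to~$Y'$, and \emph{outer} if it is disjoint from~$Y$. The letters $y,y',y''$ denote vertices of $Y$, and $s,s'$ denote vertices of~$Y'$.

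If $k=3$, let $L_Y$ consist of all gadgets inside $Y\cup Y'$ which are not inside~$Y$. If $k\ge4$, each gadget used below either avoids $Y$, or meets $Y$ in a segment $s,y,s'$ or $s,y,y',s'$ of its cycle and has $\tau=Y'\sm\{s,s'\}$. All unspecified vertices are new and chosen at random. All signs are random, except that at most two are prescribed. In either case the chains are supported on inner, star and outer pairs. We will use $(O_k(\ell))^{O_k(1)}$ gadgets, so \ref{R1} and \ref{R2} will be clear.

\step{Step 1: Representing elementary chains.}
Call a chain \emph{available} if it is a sum of $(O_k(\ell))^{O_k(1)}$ terms $\pm a(g)$. Let $\zeta$ be an elementary chain. By subtracting triangles, we can make it vanish on all pairs which avoid a fixed vertex of~$Y$. The remaining entries are then divisible by~$k$. So $\zeta$ is a sum of $O_k(1)$ chains of the form $\triangle(yy'y'')$ or $k[yy']$. Note also that
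\begin{equation}\label{eq:cone}
\triangle(yy'y'')=\triangle(syy')+\triangle(sy'y'')+\triangle(sy''y).
\end{equation}

Suppose that $k=3$, and write $\equiv$ for equality up to an available chain. By~\eqref{eq:phi}, we have $3[yy']\equiv\triangle(syy')\equiv3[y's]\equiv\triangle(y'ss')\equiv3[ss']$. Exchanging $y$ and $y'$ gives $6[ss']\equiv0$, and then~\eqref{eq:cone} gives $\triangle(yy'y'')\equiv3[ss']$. Since the entries of $\zeta$ have an even sum, it is a sum of an even number of these chains. Hence $\zeta\equiv0$.

Suppose that $k\ge4$. Along with any gadget, we include in $L_Y$ the $\ell$ gadgets obtained by changing one of its signs. By~\eqref{eq:gadget}, this makes each $\varphi_\tau(x_i,x_{i+1})$ available, and hence also the cycle~$Z$. Every outer $4$-cycle is the difference of two outer $\ell$-cycles. As $\ell$ is odd, every outer triangle is an outer $\ell$-cycle minus $(\ell-3)/2$ outer $4$-cycles. So outer triangles are available, and thus so are outer cycles of length at most~$\ell$. Subtracting such cycles from $\ell$-cycles which meet~$Y$, we see that $\triangle(sys')$ and the $4$-cycle $syy's'$ are available. Hence so is $\triangle(syy')$, which is this $4$-cycle minus $\triangle(sy's')$. Now \eqref{eq:cone} and \eqref{eq:phi} show that $\triangle(yy'y'')$ and $k[yy']$ are available.

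Fix a representation of each elementary chain, and let $h_1$ bound the entries of all their partial sums.

\step{Step 2: Making room.}
Give each inner or star pair $f$ the sign of $z(f)$, with zero counted as positive. A chain \emph{shrinks} $f$ if its entry at $f$ has the opposite sign. There are gadgets whose chains, on the pairs meeting $Y$, are equal to $[sy]-[s'y]$. There are also gadgets for which we get $2[sy]+[s'y]$ if $k=3$, and $\sum_{v\in Y'}[vy]$ if $k\ge4$. (For $k\ge4$, take the segment $s,y,s'$ with equal or opposite signs on its two arcs.)

So, whatever the signs are, each star pair is shrunk by some term $\pm a(g)$ which vanishes on the inner pairs and shrinks every star pair on which it is non-zero. Similarly, each inner pair is shrunk by some term which vanishes on the other inner pairs.

The route has four parts. First, for each star pair, take $20h_1$ copies of its term. Second, for each inner pair, take $h_1$ copies of its term. Third, take the representation of~$\zeta$. Fourth, undo the first two parts in reverse order. The second part changes each star pair by at most $12h_1$. It follows that along the route, no inner or star pair $f$ moves beyond both $z(f)$ and $z(f)+\zeta(f)$ in the direction of its sign. For suitable~$h$, no pair moves by more than $h$ in either direction, and this gives~\ref{R3}. There are $O_k(1)$ choices for $\zeta$ and the signs, and so only $O_k(1)$ routes are needed.
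\end{proof}

We also need the subadditivity of entropy (see~\cite[Chapter~4]{BLM}), in the following form. Let $\mu$ be a product probability measure on a finite set with $d$ coordinates. An \emph{$f$-line} is obtained by fixing all coordinates other than~$f$. Then for every set $S$,
\begin{equation}\label{eq:entropy}
\mu(S)\log\frac1{\mu(S)}\le\sum_f\sum_{f\text{-lines }K}\mu(K)\,\mu(S\mid K)\log\frac1{\mu(S\mid K)}.
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:absorb}]
Let $h$ be as in Lemma~\ref{lem:routes}. Put $\sigma:=hR$ and $\Gamma:=C_2h\log(2\sigma)$, where $C_2$ is large in terms of~$k$. The \emph{level} of an integer $x$ is $\lambda(x):=\lfloor x/2k\rfloor$. Let $J$ be the interval of integers $x$ with $|\lambda(x)|\le\Gamma\sigma$, and define a probability measure on $\Omega:=\Lambda\cap J^d$ by
\[
\mu(z)\propto\prod_f e^{-|\lambda(z(f))|/\sigma}.
\]
If $z,z'\in\Omega$ and $\|z-z'\|_1\le h$, then $\mu(z')\ge\mu(z)/e$.

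\step{Step 1: A product structure.}
Fix distinct vertices $v_0,v_1$. List the pairs so that those avoiding $v_0$ come first and $v_0v_1$ comes last. Given the earlier entries of $z\in\Lambda$, the possible values of $z(f)$ form a residue class modulo some~$m_f$. Here $m_f=1$ if $v_0\notin f$ and $m_f=k$ otherwise, except that $m_{v_0v_1}=6$ if $k=3$. So the integers $\lfloor z(f)/m_f\rfloor$ are independent coordinates for~$\Lambda$. As $m_f$ divides $2k$, each of them determines the corresponding level. Hence $\mu$ is a product measure in these coordinates. Moreover, consecutive points of an $f$-line differ by an elementary chain on any $4$-set containing $f\cup\{v_0,v_1\}$.

There is $D_*=d\log(O_k(\sigma))$ such that $\mu(z)\ge e^{-D_*}$ for all $z\in\Lambda$ with $\|z\|_\infty\le R$. Call a pair $f$ \emph{saturated} in $z$ if $|\lambda(z(f))|>\Gamma\sigma/2$, and call $z$ \emph{heavy} if more than $d/(8h)$ pairs are saturated. The levels are independent under~$\mu$. So by the choice of $C_2$, the heavy points have total measure at most
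\[
2^d\big(O(e^{-\Gamma/2})\big)^{d/(8h)}\le e^{-2D_*}.
\]

\step{Step 2: An isoperimetric inequality.}
Let $T\subseteq\Omega$ and let $S$ be $T$ or $\Omega\sm T$. For a chain $a$ put
\[
N(a):=\sum_{z\in T,\ z+a\in\Omega\sm T}\min\{\mu(z),\mu(z+a)\},
\]
so that $N(a)\le\mu(S)$. We claim that there is $A=O_k(\Gamma\sigma h^3n^2)$ such that whenever $\cG$ is $c$-dense and $e^{-D_*}\le\mu(S)\le1/2$, we have
\begin{equation}\label{eq:iso}
\frac1M\sum_{g\in\cG}N(a(g))\ge\frac{\mu(S)}{A}\log\frac1{\mu(S)}.
\end{equation}

Consider a line $K$ with conditional measure~$\nu$, and put $s:=\nu(S)$. Call $z\in K$ a \emph{border point} if exactly one of $z$ and its successor on $K$ lies in~$T$. Every point of $K$ has $\nu$-measure at least $e^{-2\Gamma}$, so $s\log(1/s)\le2\Gamma\min\{s,1-s\}$. One of $K\cap S$ and $K\sm S$ avoids the point with coordinate zero, and this set is covered by the tails of $K$ beyond the border points. By exponential decay, the tail beyond $z$ has measure $O_k(\sigma)\nu(z)$. So $\min\{s,1-s\}$ is at most $O_k(\sigma)$ times the $\nu$-measure of the border points.

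Let $B_f$ be the $\mu$-measure of the border points of $f$-lines which are not heavy. Then~\eqref{eq:entropy} gives
\begin{equation}\label{eq:lines}
\mu(S)\log\frac1{\mu(S)}\le O_k(\Gamma\sigma)\sum_f\big(B_f+e^{-2D_*}\big).
\end{equation}
The terms $e^{-2D_*}$ contribute $o(\mu(S))$, which is negligible.

To bound $B_f$, take a $4$-set $Y\supseteq f\cup\{v_0,v_1\}$ and apply Lemma~\ref{lem:routes}. Let $z$ be a border point counted by~$B_f$. By \ref{R1} and \ref{R2}, with probability at least $1/2$ we have $L_Y\subseteq\cG$ and no pair of $Q$ is saturated in~$z$. In this case \ref{R3} gives a route from $z$ to its successor which stays in~$\Omega$. Some step of this route has exactly one end in~$T$, and both ends of this step have measure at least $\mu(z)/e$. There are at most $h^2$ choices for a route and a step in it. Given these, the starting point of the step determines~$z$. Therefore
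\[
B_f\le2eh^2\,\ex\sum_{g\in L_Y\cap\cG}\big(N(a(g))+N(-a(g))\big).
\]
Now choose $v_0,v_1$ and $f$ uniformly at random, and then choose $Y$ uniformly among the $4$-sets containing them. Then $Y$ is uniformly random. By~\ref{R1}, the expectation of $\sum_fB_f$ is therefore at most $O(dh^3/M)\sum_{g\in\cG}N(a(g))$. Averaging~\eqref{eq:lines} over $v_0,v_1$ proves~\eqref{eq:iso}.

\step{Step 3: Growth and erosion.}
We stop the process if some $\cG_t$ is not $c$-dense; whp this does not happen. Let $T_t$ be the set of points of $\Omega$ which are subset sums of the chains $a(g_i)$ with $i\le t$ and $g_i\in\cG_i$. Thus $T_0=\{0\}$. If $g_{t+1}\in\cG_{t+1}$, then $\mu(T_{t+1})\ge\mu(T_t)+N(a(g_{t+1}))$, where $N$ refers to~$T_t$.

Let $S_t:=T_t$ if $\mu(T_t)\le1/2$, and $S_t:=\Omega\sm T_t$ otherwise. Put $D_t:=\log(1/\mu(S_t))$. Let $X:=N(a(g_{t+1}))/\mu(S_t)$ if $g_{t+1}\in\cG_{t+1}$, and $X:=0$ otherwise. Then $0\le X\le1$. By~\eqref{eq:iso}, the conditional expectation of $X$ is at least $D_t/A$ as long as $D_t\le D_*$.

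The first phase lasts while $\mu(T_t)\le1/2$. During this phase, $\log2\le D_t\le D_*$, and $\log(1/\mu(T_t))$ decreases by at least $\log(1+X)\ge X/2$ in each step. So the probability that the phase lasts for $t$ steps is $O(D_*)(1-\frac1{2A})^t$.

The second phase lasts while $D_t\le D_*$. Now $D_{t+1}\ge D_t+X$, and so
\[
\frac1{D_{t+1}}\le\frac1{D_t}\Big(1-\frac X{3D_t}\Big).
\]
So the probability that this phase lasts for $t$ steps is $O(D_*)(1-\frac1{3A})^t$.

Since $D_*\le n^3$, whp both phases are over after $20A\log n$ steps, and this is at most $m$ if $C_0$ is large enough. Then $\mu(\Omega\sm T_m)<e^{-D_*}$, so $T_m$ contains every $z\in\Lambda$ with $\|z\|_\infty\le R$.
\end{proof}

\subsection{Divisibility and dead ends}
We next show that conditioning on divisibility is harmless.

\begin{lemma}\label{lem:div}
There exists $\beta=\beta(k)>0$ such that the following holds. Let $\cA$ be a family of $k$-sets in which each vertex lies at most $\beta n^{k-1}$ times. Fix which members of $\cA$ are edges, and make every other $k$-set an edge independently with probability~$q$, where $1/(2n)\le q\le1/2$. Then the resulting $k$-graph is divisible with probability $(1+o(1))k^{1-n}$, uniformly in these choices.
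\end{lemma}

\begin{proof}
The probability equals $k^{-n}\sum_{\chi\in\bZ_k^V}\ex\exp\big(\frac{2\pi i}k\sum_v\chi_v\deg(v)\big)$. Each of the $k$ constant vectors contributes $1$ to the sum. Suppose that $s\ge1$ vertices lie outside the largest level set of~$\chi$, which has size at least $n/k$. For small~$\beta$, at least $2\beta sn^{k-1}$ $k$-sets contain exactly one of these vertices, and at least half of them lie outside~$\cA$. Each such set $e$ has $\sum_{v\in e}\chi_v\ne0$, and so contributes a factor of modulus at most $e^{-\Omega(q)}$. Hence the non-constant vectors contribute at most $k\sum_{s\ge1}(kn)^se^{-\Omega(qsn^{k-1})}=o(1)$.
\end{proof}

Call an event \emph{local} if it is determined by $O(n)$ given $k$-sets. By Lemma~\ref{lem:div}, conditioning on divisibility changes the probability of a local event by a factor of only $1+o(1)$.

\begin{lemma}\label{lem:dead}
Let $k\ge3$ and $1\le np=O(\log n)$, and define $c_n$ as in Theorem~\ref{thm:sharp}. The probability that $\Gd$ has no dead end tends to $0$, to $\exp(-e^{-(k-1)x}/(k-1)!)$ or to $1$, according as $c_n$ tends to $-\infty$, to $x$ or to~$\infty$.
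\end{lemma}

\begin{proof}
Put $r:=(1-p)^{n-k}$. In $G^k(n,p)$, a given $k$-set is a dead end with probability $\pi:=pr^{k-1}(k-(k-1)r)$. For $j$ disjoint $k$-sets these events are independent. If any $j$ distinct $k$-sets are dead ends, then they have $j(k-1)$ distinct facets which lie in no further edge, so this has probability $O(\pi^j)$. These events are local. Hence the $j$th factorial moment of the number of dead ends in $\Gd$ is $(1+o(1))(\binom nk\pi)^j$. In the three cases, $\binom nk\pi$ tends to $\infty$, to $e^{-(k-1)x}/(k-1)!$ and to~$0$. Now use Chebyshev's inequality, the method of moments and Markov's inequality, respectively.
\end{proof}

\subsection{Setting aside random tuples}
Let $\theta>0$ be sufficiently small in terms of~$k$, put $\eta:=\theta^2$, and let $\gamma>0$ be a constant. We form \emph{classes} $0,1,2,3_1,\dots,3_{k-3},4$ by including each tuple in class $j$ with probability~$q_j$, all independently. Here
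\[
q_1=q_4:=\frac{\gamma\log n}n,\qquad q_2:=\frac{q_1}\theta,\qquad q_{3_i}:=\frac{q_1}{\theta^2},\qquad
q_0:=\begin{cases}q_1&\text{if }k=3,\\ \sqrt{\log n}/n&\text{if }k\ge4.\end{cases}
\]
We call the classes other than class $0$ \emph{positive}. A $k$-set \emph{carries} those members of the classes which are orderings of it, and it is \emph{shared} if it carries at least two. The $k$-sets which carry a tuple form a binomial random $k$-graph $G_A$, with some density $p_A=O_k(q_1/\theta^2)$.

If $2p_A\le p\le1/2$, we can write $G^k(n,p)=G_A\cup G_B$, where $G_B$ is an independent binomial random $k$-graph with density between $p/2$ and~$p$. The probability that $G_A$ has a vertex of degree more than $\beta n^{k-1}$ is $o(k^{-n})$. So Lemma~\ref{lem:div}, applied with $\cA=G_A$, shows that
\begin{equation}\label{eq:transfer}
\parbox{0.85\textwidth}{\emph{any property which the classes have whp also holds whp when $G_A\cup G_B$ is conditioned to be divisible.}}
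\end{equation}
The remark on local events also remains valid when these events refer to the classes.

We treat two settings simultaneously.
\begin{enumerate}
\item[(U)] $k\ge3$, the constant $\gamma$ is sufficiently large in terms of $k$ and~$\theta$, and $G$ is an arbitrary divisible $k$-graph on $V$ containing~$G_A$.
\item[(S)] $k\ge4$ and $(1-\frac1{2k})\log n\le np=O(\log n)$, the constant $\gamma$ is small enough that $2p_A\le p$, and $G$ is $G_A\cup G_B$ conditioned to be divisible.
\end{enumerate}

\begin{lemma}\label{lem:A}
Whp the following hold.
\begin{enumerate}[label=\upshape(A\arabic*)]
\item\label{A1} Every facet lies in $O(\log n)$ tuples of the classes, in $O_k(q_1n)$ tuples of class~$0$, and in at most $k$ shared sets. Every $(k-2)$-set lies in at most $\sqrt n$ shared sets.
\item\label{A2} For every positive class $j$, every $\tau$ and all $U,U'\subseteq V$, class $j$ contains at most $q_j|U||U'|+\eta q_jn(|U|+|U'|)$ tuples $(x,\tau,y)$ with $x\in U$ and $y\in U'$. The same holds for tuples $(\tau,x,y)$.
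\item\label{A3} For every class $j$, the sum of the chains~\eqref{eq:w} over class $j$ has entries of size $O_k(\sqrt{n^{k-2}q_j\log n})$. The same holds for the sum of $\varphi_\tau(x,y)$ over the tuples $(\tau,x,y)$ of class~$j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Standard binomial tail bounds give~\ref{A1}. In~\ref{A3}, the entry at $uv$ is a sum of independent bounded variables, one for each tuple containing $u$ and~$v$. Exchanging $u$ and $v$ shows that its mean is zero, and Bernstein's inequality applies.

For~\ref{A2}, put $s:=|U|+|U'|$. The mean is at most $q_js^2/4$, so by Chernoff's bound the failure probability is at most $\exp(-\frac12\eta q_jns\log(1+4\eta n/s))$. There are at most $(2en/s)^s$ choices for $U$ and $U'$. As $q_jn\to\infty$, the union bound gives a total of $n^{-\omega(1)}$.
\end{proof}

Call a facet \emph{good} if for each of its orderings $\bx$, each positive class $j$ and each $i\in[k]$, there are $(1\pm\eta)q_jn$ tuples in class $j$ which become $\bx$ when the $i$th entry is deleted. Otherwise the facet is \emph{bad}. A word is good if its facet is good, and an edge of $G$ is \emph{special} if it has a bad facet.

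By Chernoff's bound, there is a constant $0<c\le1/4$ such that each facet is bad with probability at most $n^{-2c}$, even if we fix the status of $O(1)$ $k$-sets. In setting~(U), whp there are no bad facets, and so the next two lemmas are only needed in setting~(S). Put $K:=\lceil k/c\rceil$. Call a facet \emph{low} if it lies in at most $2K$ edges of~$G$; note that low facets are bad. Two facets are \emph{adjacent} if they lie in a common edge of~$G$.

\begin{lemma}\label{lem:B}
In setting {\upshape(S)}, whp the following hold.
\begin{enumerate}[label=\upshape(B\arabic*)]
\item\label{B1} Every facet is adjacent to at most $K$ bad facets.
\item\label{B2} Every facet has at most $k-1$ low facets within distance two.
\item\label{B3} Every $(k-2)$-set lies in at most $n^{1-c}$ bad facets and in $O(n^{1-c}\log n)$ special edges.
\end{enumerate}
\end{lemma}

\begin{proof}
We use union bounds over local events, so we may ignore the conditioning. Fix $t=O(1)$ distinct facets, and condition on $O(1)$ given $k$-sets being edges. Only $O(1)$ $k$-sets contain two of these facets. So all of them are bad with probability at most $n^{-2ct}$, and all of them are low with probability at most $e^{-tnp}(\log n)^{O(1)}$.

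The expected number of ways to choose a facet and $t$ facets within distance two of it, together with edges which witness this, is $n^{k-1}(\log n)^{O(1)}$. Indeed, each new edge adds one vertex to a facet which is already determined, and this contributes a factor of $O(np)$. Taking $t=K+1$ gives~\ref{B1}. Taking $t=k$ gives~\ref{B2}, as $knp\ge(k-1/2)\log n$.

Now fix a $(k-2)$-set $P$. Let $X$ count the bad facets which contain $P$ or lie in an edge containing~$P$. In the same way, the $t$th factorial moment of $X$ is $O((n^{1-2c}\log n)^t)$. For a large constant~$t$, this shows that whp $X\le n^{1-c}$ for all~$P$. Since whp every facet lies in $O(\log n)$ edges, \ref{B3} follows.
\end{proof}

\begin{lemma}\label{lem:special}
Suppose that \ref{B1} and \ref{B2} hold and that $G$ has no dead end. Then the special edges have an arrangement which is a union of directed walks, each starting and ending at a good word.
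\end{lemma}

\begin{proof}
Call a special edge \emph{tangled} if it has at least two bad facets. Otherwise call it a \emph{spur} of its unique bad facet. By~\ref{B1}, each facet lies in at most $K$ tangled edges. Note that an edge can be ordered so that it starts at any given ordering of one of its facets, or so that it starts and ends on any two given facets.

Let $e$ be an edge with $k-1$ low facets. By~\ref{B2}, its remaining facet is not low. Since $e$ is not a dead end, one of its low facets lies in another edge~$e'$. By~\ref{B2}, the edge $e'$ has no other low facet, and it is not chosen for any other~$e$. So we can arrange $e'$ and $e$ as a walk whose two end facets are not low. Every remaining tangled edge has two facets which are not low, and we make it a walk of length one between them.

If one of these walks ends on a bad facet $S$, then the corresponding end edge is tangled. So $S$ is an end at most $K$ times. As $S$ is not low, it has more than $K$ spurs, and none of these has been used. We extend each such end by its own spur, thereby reaching a good word. Finally, we make each unused spur a walk of length one between two of its good facets.
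\end{proof}

To find gadgets when $k\ge4$, we use a consequence of a theorem of Friedman and Krivelevich~\cite[Theorem~3]{FK}. There are constants $\alpha,\alpha'>0$ such that the following holds for large~$N$: if any two disjoint sets of at least $\alpha N$ vertices in an $N$-vertex graph are joined by an edge, then the graph has cycles of all lengths between $\alpha'\log N$ and~$N/2$.

Put $R:=4$ if $k=3$, and $R:=n^{k-3-c/2}$ if $k\ge4$.

\begin{lemma}\label{lem:gadgets}
Whp there is a family of gadgets, formed by tuples of class~$0$, such that every $z\in\Lambda$ with $\|z\|_\infty\le R$ is a subset sum of their chains. The tuples of these gadgets lie on distinct $k$-sets, which have only good facets and carry no tuple of a positive class.
\end{lemma}

\begin{proof}
By~\eqref{eq:transfer} we may ignore the conditioning. Reveal the positive classes, which determines the good facets. Let $m$ be as in Lemma~\ref{lem:absorb}.

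Suppose that $k=3$. As $\gamma$ is large, whp class $0$ has at least $m$ tuples. Condition on its size and reveal its tuples in a random order. Let $\cG_t$ consist of the gadgets whose $3$-set carries no tuple revealed so far. By~\ref{A1}, whp each $\cG_t$ is $\frac12$-dense. So Lemma~\ref{lem:absorb} applies.

Suppose that $k\ge4$. For each $\tau$, join $x$ and $y$ if exactly one of $(\tau,x,y)$ and $(\tau,y,x)$ is in class~$0$. This gives a binomial random graph on $V\sm\tau$ whose average degree tends to infinity. With probability $1-e^{-\omega(n)}$, any two disjoint sets of $\alpha n/2$ vertices are joined by an edge. Then every set of $n/2$ vertices contains an $\ell$-cycle, and so there are $N:=\lceil n^{1-c/4}\rceil$ disjoint $\ell$-cycles. Choose a sequence of $N$ such cycles, each with a starting vertex and a direction, uniformly at random. Class $0$ determines their signs.

By symmetry, we obtain a uniformly random sequence of $N$ gadgets on $\tau$ with disjoint cycles. (In the unlikely event that the cycles do not exist, we use a fictitious sequence with this distribution.) These sequences are independent for different~$\tau$. So by Chernoff's bound, whp each vertex lies on one of these cycles for only an $O(N\ell/n)$-proportion of the~$\tau$.

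At step $t$, choose $\tau$ uniformly at random and let $g_t$ be the next gadget in its sequence. Since $m=n^{k-1-c/2+o(1)}$, whp no sequence runs out. Let $\cG_t$ consist of the gadgets $g$ such that
\begin{itemize}
\item the sequence of its $\tau$ has not run out, and its cycle avoids the cycles revealed so far for this~$\tau$;
\item its $k$-sets have only good facets, and carry no tuple of a positive class or of an earlier gadget.
\end{itemize}
Each member of $\cG_t$ has conditional probability at least $1/M$ of being~$g_t$.

Now prescribe at most two vertices of the cycle and complete the gadget at random. The first condition fails with probability $O(N\ell^2/n)$. Each facet of each $k$-set of the gadget contains a vertex of~$\tau$, which is random. So by \ref{A1} and the first part of~\ref{B3}, the second condition fails with probability $O(\ell n^{-c})$. Thus whp all $\cG_t$ are $(c/5)$-dense, and Lemma~\ref{lem:absorb} applies.
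\end{proof}

\subsection{Flows}
From now on we assume that the conclusions of Lemmas \ref{lem:A}, \ref{lem:B} and~\ref{lem:gadgets} hold, and that there are no bad facets in setting~(U).

We \emph{keep} a tuple of a positive class if its $k$-set has only good facets and carries no other tuple of a positive class. We keep a tuple of class $0$ if it belongs to a gadget of Lemma~\ref{lem:gadgets}, or if its $k$-set has only good facets and is not shared. Then the kept tuples lie on distinct edges of $G$, none of which is special. Every other tuple of the classes lies on a special edge or a shared set. By \ref{A1}, \ref{B1} and \ref{B3},
\begin{equation}\label{eq:drop}
\parbox{0.85\textwidth}{\emph{each good facet lies in $O(1)$ special edges and shared sets, and if $k\ge4$ then each pair of vertices lies in $O(n^{k-3-c}\log n)$ of them.}}
\end{equation}

Let $V_\tau$ be the set of $x$ such that $\tau\cup\{x\}$ is a good facet. The \emph{hub} of $\tau$ consists of the words $(x,\tau)$ and $(\tau,x)$ with $x\in V_\tau$. A \emph{demand} is a real function with sum zero.

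\begin{lemma}\label{lem:local}
Fix a positive class $j$. For each $\tau$, let $E_\tau$ be the set of pairs $(x,y)$ such that $(x,\tau,y)$ is a kept tuple of class~$j$. Consider the following digraphs.
\begin{enumerate}[label=\upshape(\roman*)]
\item\label{one} The digraph on $V_\tau$ with arc set $E_\tau$.
\item\label{two} The digraph on the hub of $\tau$ with an arc from $(x,\tau)$ to $(\tau,y)$ for each $(x,y)\in E_\tau$, and an arc from $(\tau,y)$ to $(x,\tau)$ for each $(x,y)\in E_{\tau'}$. Here $\tau'$ is any fixed reordering of~$\tau$, possibly $\tau$ itself.
\end{enumerate}
In both, every cut whose smaller side has size $s$ is crossed by at least $q_jns/4$ arcs in each direction. Hence any demand with entries of size at most $q_jn/4$ can be met by a flow with unit capacities. The same holds in \ref{one} if we use the tuples $(\tau,x,y)$ instead.
\end{lemma}

\begin{proof}
By goodness and~\eqref{eq:drop}, all indegrees and outdegrees in $E_\tau$ are at least $(1-2\eta)q_jn$. So by~\ref{A2}, for $U,U'\subseteq V_\tau$ the number of pairs in $E_\tau$ from $U$ to $V_\tau\sm U'$ is at least
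\[
q_jn\big(|U|-|U||U'|/n-3\eta(|U|+|U'|)\big),
\]
and the same holds with the directions reversed. For \ref{one}, take $U=U'$ of size $s\le n/2$. For \ref{two}, add the bounds for $E_\tau$ and $E_{\tau'}$, where $|U|+|U'|=s\le n$. In both cases we obtain at least $q_jns(1/2-6\eta)$ arcs. The statement on flows follows from the max-flow min-cut theorem.
\end{proof}

\begin{lemma}\label{lem:global}
Let $\cN$ be either the set of all good words, or, if $k\ge4$, the set of good words in which a given vertex $u$ is immediately followed by a given vertex~$v$. Every demand $F$ on $\cN$ is a sum of demands $F_\tau$ on the hubs contained in~$\cN$, with $\|F_\tau\|_\infty=O_k(\|F\|_\infty)$.
\end{lemma}

\begin{proof}
We join any $\bx,\bx'\in\cN$ by a random sequence of $O_k(1)$ words, in which consecutive words lie in a common hub. In the first case, choose $k-1$ new vertices at random and shift them into $\bx$ from the right, one at a time. In the second case, shift new random vertices in from the right until $u$ is the first entry, and then shift $k-3$ new random vertices in from the left. Do the same for $\bx'$, using the same final $k-1$ or $k-3$ vertices, so that the two sequences meet.

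Every intermediate word contains a new random vertex. So by~\ref{B3}, all words are good with probability at least $1/2$, and we condition on this. Before conditioning, the construction is invariant under all permutations of $V$ (fixing $u$ and $v$ in the second case). Moreover, most words of the relevant form are good. Hence, summed over all $\bx$ and $\bx'$, the expected number of visits to any given word is $O_k(|\cN|)$. Now write
\[
F=\frac1{|\cN|}\sum_{\bx,\bx'\in\cN}F(\bx)\,(\mathbf 1_{\bx}-\mathbf 1_{\bx'}).
\]
Replace each difference by the expectation of the corresponding telescoping sum, and collect the terms belonging to each hub.
\end{proof}

In particular, any two good words are linked by a sequence of intersecting hubs.

\subsection{Proof of Theorems \ref{thm:sharp} and \ref{thm:universal}}
It remains to assemble the tour.

\begin{lemma}\label{lem:main}
In setting {\upshape(U)}, whp every choice of $G$ has an Euler tour. In setting {\upshape(S)}, whp $G$ has an Euler tour or a dead end.
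\end{lemma}

\begin{proof}
We continue to make the above assumptions, and in setting (S) we also assume that $G$ has no dead end.

\step{Step 1: An initial arrangement.}
Use all kept tuples, and arrange the special edges as in Lemma~\ref{lem:special}. For any edge, the average contribution of its $k!$ orderings to $(b,w)$ is zero. So by Lemma~\ref{lem:BF}, we can arrange the remaining edges so that they contribute $O_k(1)$ to every entry of $b$ and~$w$.

Now $b$ vanishes on all bad words. We will only reorder kept tuples, so this remains true. By goodness, \ref{A1} and~\eqref{eq:drop}, and since $\eta q_j\le q_1$ for all $j$, we have
\begin{equation}\label{eq:b}
\|b\|_\infty=O_k(q_1n).
\end{equation}
This bound survives any reordering of the kept tuples of classes $0$ and~$1$.

\step{Step 2: Making $w$ small.}
We claim that class $1$ can be reordered so that $\|w\|_\infty\le R$ and, if $k\ge4$, so that every $b(S)$ is even.

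Suppose that $k=3$. Let $w_0$ be the contribution to $w$ of all edges except those of the kept tuples of class~$1$. By \ref{A3} and~\eqref{eq:drop}, $\|w_0\|_\infty=O(\sqrt{\gamma/\theta}\log n)$ with an absolute constant, and this is at most $q_1n/5$ as $\gamma$ is large. For each vertex $v$, apply Lemma~\ref{lem:local}\ref{two} with $\tau=\tau'=(v)$ and divide the flow by~$5$. This gives weights $\rho(x,v,y)\in[-1/5,1/5]$ on the kept tuples of class~$1$ such that, for all~$x$,
\[
\sum_y\rho(x,v,y)=\sum_y\rho(y,v,x)=-w_0(vx)/4.
\]
Hence $\sum\rho(x,v,y)([vx]+[vy])=-w_0$. For a tuple of weight~$\rho$, give each of the six orderings of its edge the coefficient $(1-\rho)/6$, and add $\rho$ to the coefficient of the tuple itself. This is a convex combination, and by~\eqref{eq:w} it contributes $\rho\,([vx]+[vy])$. Lemma~\ref{lem:BF} now gives orderings with $\|w\|_\infty\le4$.

Suppose that $k\ge4$. Let $H_\tau$ be the multigraph on the good facets with an edge between $\tau\cup\{x\}$ and $\tau\cup\{y\}$ for each kept tuple $(\tau,x,y)$ of class~$1$. By Lemma~\ref{lem:local}, no $H_\tau$ has a bridge. By Lemmas \ref{lem:local} and~\ref{lem:global}, their union is connected. As $\sum_Sb(S)=0$, the union has a subgraph whose vertices of odd degree are exactly the facets with $b(S)$ odd.

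Take the symmetric difference of this subgraph with a uniformly random even subgraph of each $H_\tau$, chosen independently, and switch the corresponding tuples. This makes every $b(S)$ even, and each kept tuple of class $1$ is switched with probability~$1/2$. By \ref{A3} and~\eqref{eq:drop}, it follows that $\|\ex w\|_\infty=O(n^{k-3-c}\log n)$.

By \eqref{eq:phi} and \ref{A1}, each entry of $w$ is affected by only $O(n^{k-3}\log n)$ of the graphs $H_\tau$, and by each of these by $O(\log n)$. So by Hoeffding's inequality, whp all entries of $w$ are within $n^{(k-3)/2}\log^3n$ of their means. We fix such an outcome, which proves the claim.

\step{Step 3: Cancelling $w$.}
By Lemma~\ref{lem:lattice}, the chain $w$ (if $k=3$) or $w/2$ (if $k\ge4$) lies in~$\Lambda$. So by Lemma~\ref{lem:gadgets}, it is a subset sum of the chains of our gadgets. Switch all tuples of these gadgets. Then $w=0$ and every $b(S)$ is even.

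\step{Step 4: Balancing the facets.}
Replacing a kept tuple $(x,\tau,y)$ of class $2$ by $(y,\tau,x)$ preserves~$w$, and transfers two units from $b(\tau\cup\{y\})$ to $b(\tau\cup\{x\})$. So we need an integral flow, in the union of the digraphs of Lemma~\ref{lem:local}\ref{one}, which meets the demand given by the integers $b(S)/2$.

Place each $b(S)/2$ on one ordering of $S$, apply Lemma~\ref{lem:global}, and identify $(x,\tau)$ with $(\tau,x)$ in each hub. By~\eqref{eq:b}, this splits our demand into demands on the sets $V_\tau$ with entries of size $O_k(q_1n)\le q_2n/4$. So by Lemma~\ref{lem:local} a real flow exists, and hence so does an integral one. After making the corresponding replacements, we have $w=0$ and $b(S)=0$ for all~$S$. Moreover, $\|b\|_\infty=O_k(q_2n)$. If $k=3$, then already $b=0$.

\step{Step 5: Balancing the words.}
Let $k\ge4$. For $u<v$, let $\cN_{uv}$ be the set of good words in which $u$ is immediately followed by~$v$. For $\bx\in\cN_{uv}$ put $\Delta_{uv}(\bx):=\mathbf 1_{\bx}-\mathbf 1_{\bx'}$, where $\bx'$ is obtained from $\bx$ by exchanging $u$ and~$v$. Adjacent transpositions generate the symmetric group, and every $b(S)$ is zero. So we can write
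\[
b=\sum_{u<v}\sum_{\bx\in\cN_{uv}}F_{uv}(\bx)\Delta_{uv}(\bx)
\]
with integer coefficients of size $O_k(q_2n)$. Each $\Delta_{uv}(\bx)$ contributes $2[uv]$ to~$w$. Since $w=0$, every $F_{uv}$ is a demand.

Suppose that $\tau$ has $u,v$ in positions $i,i+1$, and obtain $\tau'$ by exchanging them. Replacing a kept tuple $(x,\tau,y)$ of class $3_i$ by $(x,\tau',y)$ adds $\Delta_{uv}(x,\tau)-\Delta_{uv}(\tau,y)$ to~$b$. Replacing a kept tuple $(x,\tau',y)$ of class $3_i$ by $(x,\tau,y)$ subtracts the same vector. These are exactly the arcs of the digraph in Lemma~\ref{lem:local}\ref{two}, and each tuple serves only one pair $uv$ and one hub.

By Lemma~\ref{lem:global}, $F_{uv}$ splits into demands on these hubs with entries of size $O_k(q_2n)\le q_{3_i}n/4$. So, as in Step~4, there is an integral flow which cancels~$F_{uv}$. Doing this for all pairs gives $b=0$.

\step{Step 6: Connectivity.}
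The kept tuples of class $4$ have not been touched. By Lemma~\ref{lem:local}\ref{two} they connect each hub, and so by Lemma~\ref{lem:global} they connect all good words. Every other arc lies on a walk which starts at a good word. So our arrangement is balanced and connected, and it yields an Euler tour.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:universal}]
Choose $\gamma$ as in setting (U), and then choose $C$ so that $2p_A\le C\log n/n$. The first statement follows from Lemma~\ref{lem:main}, as $G^k(n,p)$ can be coupled to contain~$G_A$. The second follows from the same lemma together with~\eqref{eq:transfer}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
By passing to subsequences, we may assume that $p$ stays in one of the following three ranges. If $np<(1-\frac1{2k})\log n$, then whp there is a dead end by Lemma~\ref{lem:dead}, and so there is no tour. If $np\ge C\log n$, then whp there is a tour by Theorem~\ref{thm:universal}, and so there is no dead end. In between, we are in setting~(S). There Lemma~\ref{lem:main} shows that whp a tour exists if and only if there is no dead end, and Lemma~\ref{lem:dead} gives the limiting probabilities.
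\end{proof}

\end{document}
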